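\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand\K{\operatorname{K}_0(\operatorname{Var}_k)}
\newcommand\LL{\mathbb L}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\M{\mathcal M}
\newcommand\ord{\operatorname{ord}}
\newcommand\Nm{\operatorname{Nm}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}
\title{Rationality, torsion and the dimension filtration in the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic. We construct a smooth irreducible $k$-variety that has the class of an affine space in $\K$ and is birational to the product of an affine space with a positive-dimensional variety of general type. Thus the cut-and-paste question of Larsen and Lunts fails even for affine space, and the class of a variety does not determine whether it is rational. We also show that $\K$ and its associated graded ring have elements of every finite additive order. Finally, over any field of characteristic $0$, we prove that $\LL-1$ is a zero divisor in $\K[\LL^{-1}]$ and that this ring does not inject into its completion.
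\end{abstract}
\maketitle

\section{Introduction}
By a variety over a field $k$ we mean a reduced separated $k$-scheme of finite type. The Grothendieck ring $\K$ has a generator $[X]$ for each isomorphism class of varieties and a relation $[X]=[Z]+[X\setminus Z]$ for each closed subvariety $Z\subseteq X$. Its multiplication comes from the product of varieties. Put $\LL=[\A^1]$.

Let $F_n$ be the subgroup generated by the varieties of dimension at most $n$, and let $\mathfrak G=\bigoplus_nF_n/F_{n-1}$. If $k$ is algebraically closed and $\mathfrak B$ is the monoid of birational classes of irreducible varieties, there is a natural surjection $\Z[\mathfrak B]\to\mathfrak G$.

Two varieties are \textbf{piecewise isomorphic} if they can be cut into finitely many locally closed pieces that are isomorphic in pairs.

\begin{que}[{\cite[Question~1.2]{LL}}]\label{LLQ}
Are two varieties with the same class in $\K$ piecewise isomorphic?
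\end{que}

Kuber connected this question with a problem of Gromov \cite[\S3.G$'''$]{Gro} and with the structure of the ring.

\begin{theorem}[\cite{Kub}]\label{Kuber}
Let $k$ be algebraically closed. Question \ref{LLQ} has a positive answer if and only if every birational self-map of a $k$-variety extends to a piecewise automorphism. In that case the additive group of $\K$ is free and $\Z[\mathfrak B]\to\mathfrak G$ is an isomorphism.
\end{theorem}

In characteristic $0$ the answer is positive for curves \cite{LS}. It is negative in general, by work of Borisov \cite{Bor}, who showed that $\LL$ is a zero divisor, and of Karzhemanov \cite{Kar}; see also \cite{HL,LSh,Zak}. We know of no earlier counterexample in which one variety is rational and the other is not.

Our main result, Theorem \ref{main}, gives such an example over every algebraically closed field. It produces a variety $Y$ of general type, with $\dim Y>0$, and a smooth irreducible variety $X$ birational to $Y\times\A^m$ such that $[X]=[\A^n]$.

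In characteristic $0$, the freeness in Theorem \ref{Kuber} was recently disproved by Becerra and Lupercio.

\begin{theorem}[{\cite[Theorem~A]{BL}}]
If $k$ has characteristic $0$, then $\K$ has elements of every finite additive order.
\end{theorem}

In Theorem \ref{torsion} we prove this for every algebraically closed field, and for $\mathfrak G$ as well. So every assertion in Theorem \ref{Kuber}, apart from the implications between them, fails in every characteristic. Over $\mathbb C$ we also find an element of order three in $F_4$; the example of order three in \cite{BL} is written with varieties of dimension $145$.

Motivic integration uses the ring $\M_k=\K[\LL^{-1}]$ and its completion $\widehat\M_k$ with respect to the subgroups generated by the elements $[X]\LL^{-i}$ with $\dim X-i\leq-m$. The following question goes back to Denef and Loeser \cite{DL}.

\begin{que}\label{DLQ}
Is the map $\M_k\to\widehat\M_k$ injective?
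\end{que}

Elements of $\K$ that vanish in $\widehat\M_k$ appear in \cite{Bor} and in \cite[Proposition~6.5]{BL}. What Question \ref{DLQ} requires is one that is nonzero in $\M_k$. Theorem \ref{kernel} gives one over every field of characteristic $0$. It is a signed sum of four elliptic curves, and it is killed by $\LL(\LL-1)^2$.

Our starting point is an idea of Ganz: isomorphic integral permutation modules give isomorphic tori, and hence a relation in $\K$. He used it for the group $\mathbb F_p^2\times\mathbb F_q^2$. We know his preprints only through the account in \cite[\S\S1--2]{BL}. Section \ref{relations} extends his relation to all finite groups.

\textbf{Conventions:} The field $k$ is arbitrary in Section \ref{relations}, algebraically closed in Sections \ref{affine} and \ref{torsionsec}, and of characteristic $0$ in Section \ref{completion}. Varieties with a group action are quasi-projective. An action is free if it is free on geometric points.

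\section{The ideal of integral relations between $G$-sets}\label{relations}
Let $G$ be a finite group and $B(G)$ its \textbf{Burnside ring}. We use the same letter for a finite $G$-set and its class. An element of $B(G)$ is determined by its \textbf{marks}, the values of the ring homomorphisms $\phi_H:S\mapsto|S^H|$ for $H\leq G$. We apply $\phi_H$ to polynomials coefficient by coefficient.

A $G$-variety $Y$ defines a $\Z[t]$-linear map
\[
\rho_Y:B(G)[t]\to\K,\qquad St^i\mapsto[(Y\times S)/G]\,\LL^i.
\]
Thus $\rho_Y(G/H)=[Y/H]$. Let $\mathcal I(G)$ be the set of differences $S-S'$ such that $\Z[S]\cong\Z[S']$ as $G$-modules. It is an ideal of $B(G)$.

The next two lemmas follow Ganz, as presented in \cite[Lemmas~2.1 and~2.2]{BL}. Over a point the second is due to R\"okaeus \cite{Rok}. We include proofs because we need them in greater generality.

\begin{lemma}\label{product}
Let $m_1,m_2$ be coprime integers. Suppose that, for $i=1,2$, the $G$-sets $S_i$ and $S'_i$ have isomorphic permutation modules over $\Z[1/m_i]$. Then $(S_1-S'_1)(S_2-S'_2)\in\mathcal I(G)$.
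\end{lemma}

\begin{proof}
Choose equivariant maps $\alpha_i:\Z[S_i]\to\Z[S'_i]$ and $\beta_i:\Z[S'_i]\to\Z[S_i]$ whose two composites are multiplication by a power $n_i$ of $m_i$. Write $u_1n_1+u_2n_2=1$. The matrices
\[
\begin{pmatrix}\alpha_2&u_1\beta_1\\ \alpha_1&-u_2\beta_2\end{pmatrix},\qquad
\begin{pmatrix}u_2\beta_2&u_1\beta_1\\ \alpha_1&-\alpha_2\end{pmatrix}
\]
are inverse isomorphisms between $\Z[S_1\times S_2]\oplus\Z[S'_1\times S'_2]$ and $\Z[S_1\times S'_2]\oplus\Z[S'_1\times S_2]$.
\end{proof}

For a $G$-set $S$ put
\[
\sigma_S(u)=\sum_{i\geq0}\operatorname{Sym}^i(S)\,u^i,\qquad Q_S(t)=t^{|S|}\sigma_S(1/t)^{-1}.
\]
The mark of $\sigma_S$ at $H$ is $\prod_O(1-u^{|O|})^{-1}$, where $O$ runs over the $H$-orbits in $S$. Hence $\phi_H(Q_S)=\prod_O(t^{|O|}-1)$, and $Q_S=t^{|S|}-St^{|S|-1}+\cdots$ is a polynomial.

\begin{lemma}\label{torus}
If $G$ acts freely on $Y$, then $[(Y\times\Gm^S)/G]=\rho_Y(Q_S)$.
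\end{lemma}

\begin{proof}
Let $J$ run over representatives of the $G$-orbits of subsets of $S$, and let $G_J$ be the stabilizer of $J$. Then
\[
t^{|S|}=\sum_J\operatorname{Ind}_{G_J}^GQ_J,
\]
since the mark of the right side at $H$ is the sum of $\prod_{O\subseteq J}(t^{|O|}-1)$ over all $H$-stable subsets $J$.

On the other hand, $(Y\times\A^S)/G$ is a vector bundle over $Y/G$. Stratifying $\A^S$ by the set of nonzero coordinates gives
\[
\LL^{|S|}[Y/G]=\sum_J[(Y\times\Gm^J)/G_J].
\]
The lemma follows by induction on $|S|$, for all groups at once.
\end{proof}

\begin{theorem}\label{monic}
For every finite group $G$ there is a monic polynomial $f_G\in\Z[t]$ such that $f_G(\LL)\rho_Y(\theta)=0$ for all $\theta\in\mathcal I(G)$ and all varieties $Y$ with a free $G$-action.
\end{theorem}

\begin{proof}
Choose a $\Z$-basis $\theta_j=S_j-S'_j$ of $\mathcal I(G)$ with $\Z[S_j]\cong\Z[S'_j]$. After adding fixed points, all these sets have the same size $n\geq1$.

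Since $\Z[\operatorname{Sym}^iS]=\operatorname{Sym}^i\Z[S]$, the series $\sigma_{S_j}$ and $\sigma_{S'_j}$ are congruent modulo $\mathcal I(G)$. So are their inverses, and therefore
\[
Q_{S'_j}-Q_{S_j}=t^{n-1}\theta_j+\sum_la_{jl}(t)\theta_l,\qquad a_{jl}\in\Z[t],\quad\deg a_{jl}<n-1.
\]
The tori $\Gm^{S_j}$ and $\Gm^{S'_j}$ are equivariantly isomorphic, so $\rho_Y$ kills the left side by Lemma \ref{torus}. By Cramer's rule we may take $f_G=\det(t^{n-1}\delta_{jl}+a_{jl})$.
\end{proof}

\section{Failure of Question \ref{LLQ} for affine space}\label{affine}
We call an irreducible variety $Y$ \textbf{of general type} if, for some $m$, the rational $m$-canonical forms having no pole along any divisorial valuation of $k(Y)$ define a generically finite map. This is the usual notion whenever $Y$ has a smooth projective model.

We construct a variety of general type with an action of a finite group whose proper quotients are all rational. The use of quotients recalls the method of Inose and Mizukami \cite{IM} for Bloch's conjecture. The pluricanonical forms below are suggested by the Fine interior of a cube; see \cite{Bat}.

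Fix distinct odd primes $\ell_1,\ell_2$ that are invertible in $k$, and put $\Gamma=\mathbb F_{\ell_1}^2\times\mathbb F_{\ell_2}^2$. Let $I_1,\dots,I_r$ be the subgroups of $\Gamma$ of prime order, so that $r=\ell_1+\ell_2+2$. Put $m_i=|I_i|$. Choosing isomorphisms $\mu_{m_i}\cong I_i$ gives a surjection $A=\prod_i\mu_{m_i}\to\Gamma$. Let $A_0$ be its kernel.

Let $C_i=\PP^1\setminus\mu_{m_i}$, with coordinate $z_i$. The function
\[
x_i=\frac1{z_i^{m_i}-1}
\]
identifies $C_i/\mu_{m_i}$ with $\A^1$. It is ramified only over $0$ and $-1$. Choose $c\in k\setminus\{0,-1,\dots,-r\}$ and define
\[
W=\{x_1+\dots+x_r=c\}\subseteq C_1\times\dots\times C_r,\qquad Y=W/A_0.
\]
The choice of $c$ makes $W$ smooth. The quotient $W/A$ is a hyperplane in $\A^r$, and the inertia group along $x_i=0$ is $\mu_{m_i}$. These groups generate $A$, so $W$ is connected. Hence $Y$ is a normal irreducible $\Gamma$-variety of dimension $d=r-1$.

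\begin{pro}\label{gentype}
The variety $Y$ is of general type.
\end{pro}

\begin{proof}
Let $v$ be a $\Z$-valued divisorial valuation of $k(Y)$ and put $\nu_i=v(x_i+1)-v(x_i)$. We first show that
\begin{equation}\label{gap}
\text{either all }\nu_i=0\quad\text{or}\quad\sum_i|\nu_i|\geq3.
\end{equation}
Let $\zeta$ be a root of unity of order $m=\ell_1\ell_2$, and let $\gamma_i\in I_i$ correspond to $\zeta^{m/m_i}$. Let $\chi$ be a character of $\Gamma$, and write $\chi(\gamma_i)=\zeta^{e_im/m_i}$. The monomial $\prod z_i^{e_i}$ is $A_0$-invariant, so it lies in $k(Y)$. Since $z_i^{m_i}=(x_i+1)/x_i$, its valuation is $\sum e_i\nu_i/m_i$. This number is an integer, which means that $\chi(\sum\nu_i\gamma_i)=1$. Thus $\sum\nu_i\gamma_i=0$ in $\Gamma$. The $\gamma_i$ generate distinct subgroups of odd prime order, and \eqref{gap} follows.

The form $\omega=dx_1\wedge\dots\wedge dx_d$ is nonzero, because $Y\to W/A$ is separable. Let $y_i$ be whichever of $x_i$ and $x_i+1$ has the larger valuation, choosing either in case of a tie. Put $\eta=\omega/(y_1\cdots y_r)$. For each $j$ the form
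\[
y_j\eta=\pm\bigwedge_{i\neq j}\frac{dy_i}{y_i}
\]
has at most a simple pole along $v$, so $\ord_v\eta\geq-1-v(y_j)$. As $\sum y_j$ is a nonzero constant, some $v(y_j)\leq0$. Hence $\ord_v\eta\geq-1$.

If all $\nu_i=0$, we even have $\ord_v\eta\geq0$. Indeed, in that case all $v(y_j)\leq0$. If one of them is negative, we use the bound above. Otherwise all the $x_j$ and $y_j$ are units at $v$, and $\eta$ is regular.

For $a\in\{1,2\}^r$ consider the tricanonical form
\[
\eta_a=\frac{\omega^{\otimes3}}{\prod_ix_i^{a_i}(x_i+1)^{3-a_i}}.
\]
Then $\ord_v\eta_a\geq3\ord_v\eta+\sum_i|\nu_i|$, which is nonnegative in both cases of \eqref{gap}. So the $\eta_a$ have no poles. Their ratios include every $(x_i+1)/x_i$, and therefore they define a generically finite map.
\end{proof}

\begin{pro}\label{class}
There are monic polynomials $f,g\in\Z[t]$, with $\deg g=d$, such that $f(\LL)\bigl([Y]-g(\LL)\bigr)=0$.
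\end{pro}

\begin{proof}
For a prime $\ell$ put
\[
\theta_\ell=\mathbb F_\ell^2-\sum_\lambda\mathbb F_\ell^2/\lambda+\ell\ \in B(\mathbb F_\ell^2),
\]
where $\lambda$ runs over the $\ell+1$ subgroups of order $\ell$. Over $\Z[1/\ell]$ the regular representation is the sum of the trivial module and one cyclotomic summand for each $\lambda$. The permutation module of $\mathbb F_\ell^2/\lambda$ is the sum of the trivial module and the summand for $\lambda$. So Lemma \ref{product} shows that Ganz's element
\[
\theta=\theta_{\ell_1}\theta_{\ell_2}=\sum_Hn_H\,\Gamma/H
\]
lies in $\mathcal I(\Gamma)$. The trivial subgroup has coefficient $1$, and $\sum_Hn_H=0$.

Let $Y_I\subseteq Y$ be the locus with stabilizer $I$. Since $|\Gamma|$ is invertible in $k$, we have $[Y/H]=\sum_I[Y_I/H]$. If $I\neq0$, it contains a line $\lambda$ in one of the two planes, and $Y_I/H=Y_I/(H+\lambda)$. Adding $\lambda$ to each subgroup in the corresponding $\theta_\ell$ gives zero: the terms for $0$ and $\lambda$ cancel, and the other $\ell$ lines cancel the $\ell$ fixed points. So only the free locus contributes to $\rho_Y(\theta)$. With $f=f_\Gamma$, Theorem \ref{monic} gives
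\[
f(\LL)\Bigl([Y]+\sum_{H\neq0}n_H[Y/H]\Bigr)=0.
\]

Now let $H\neq0$. Then $H$ contains some $I_j$, so its preimage in $A$ has the form $\mu_{m_j}\times A'$ with $A'\subseteq\prod_{i\neq j}\mu_{m_i}$. Solving the equation of $W$ for $x_j$ gives
\[
Y/H\cong\Bigl(\prod_{i\neq j}C_i\Bigr)\Big/A'.
\]
Each $C_i$ is obtained from $\Gm$ by adding two fixed points and removing $\mu_{m_i}$. By inclusion and exclusion, $[Y/H]$ is therefore an integer combination of classes of split tori, and the only term of dimension $d$ is $\Gm^d/A'$. So $[Y/H]=g_H(\LL)$ with $g_H$ monic of degree $d$. Take $g=-\sum_{H\neq0}n_Hg_H$.
\end{proof}

It remains to correct the terms of lower dimension.

\begin{lemma}\label{realize}
Let $j\geq0$, $a\geq1$ and $\xi\in F_{j-1}$. Then $a\LL^j+\xi$ is the class of a closed subvariety of $\A^{j+1}$ that is disjoint from some hyperplane.
\end{lemma}

\begin{proof}
For $j=0$ take $a$ points. Let $j\geq1$. Every irreducible variety of dimension $j-1$ is birational to a hypersurface in $\A^j$, and a hypersurface has infinitely many translates. Hence
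\[
\xi\equiv[A_1]+\dots+[A_s]-[B]\pmod{F_{j-2}}
\]
for reduced hypersurfaces $A_i,B\subseteq\A^j$, where $B$ may be empty.

Let $D\subseteq\A^j$ be the union of $B$ with $N=s+a+1$ parallel hyperplanes that are not components of $B$. Let $h$ be an equation of $D$. In $\A^1\times\A^j$ take $a$ of the disjoint hypersurfaces $x_0h=\text{const}\neq0$. Their total class is $a(\LL^j-[D])$. What remains to be realized is
\[
\xi+a[D]=[A_1]+\dots+[A_s]+(a-1)[B]+(aN\LL^{j-1}+\xi'),\qquad\xi'\in F_{j-2}.
\]
The locus $h=0$ in $\A^1\times\A^j$ contains $N$ disjoint hyperplanes, none of which meets the chosen hypersurfaces. Place the $A_i$ and $a-1$ copies of $B$ in $s+a-1$ of them. Realize the last term in one more, by induction. One hyperplane is left empty.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field. There are a smooth variety $U$ of general type, of dimension $d>0$, and a dense open subvariety $X\subseteq U\times\A^{n-d}$ such that
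\[
[X]=[\A^n]\quad\text{in }\K.
\]
\end{theorem}

\begin{proof}
Let $U$ be the smooth locus of $Y$, blown up at finitely many points. It is of general type by Proposition \ref{gentype}. The singular locus of $Y$ has codimension at least $2$, and each blow-up adds $\LL+\dots+\LL^{d-1}$. So, by Proposition \ref{class}, we can arrange that
\[
f(\LL)[U]=f(\LL)(\LL^d+b\LL^{d-1}+\delta),\qquad b\geq1,\quad\delta\in F_{d-2}.
\]
Write $f=t^{e-d}+f_1t^{e-d-1}+\cdots$ and $f(\LL)[U]=\LL^e+\epsilon$. Then $\epsilon\equiv(f_1+b)\LL^{e-1}$ modulo $F_{e-2}$. Put
\[
N=d+3,\qquad n=eN,\qquad m=n-d,\qquad s=m-2-e\geq0,
\]
and
\[
\gamma=f(\LL)\Bigl(\LL^s+\sum_{i=0}^{N-1}(-\epsilon)^i\LL^{e(N-1-i)}\Bigr).
\]
Then $\gamma\equiv\LL^m-b\LL^{m-1}$ modulo $F_{m-2}$. Summing the geometric series gives
\[
[U]\gamma=\LL^n+\LL^{m-2}+\xi,\qquad\xi=\LL^s\epsilon-(-\epsilon)^N\in F_{m-3}.
\]

By Lemma \ref{realize} there is a closed subvariety $Z_1\subseteq\A^m$ of class $\LL^m-\gamma$ that misses a hyperplane. By the same lemma, this hyperplane contains a closed subvariety $Z_2$ of class $\LL^{m-2}+\xi$. Choose a point $u\in U$ and put
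\[
X=\bigl(U\times(\A^m\setminus Z_1)\bigr)\setminus(\{u\}\times Z_2).
\]
Then $[X]=[U]\gamma-[Z_2]=\LL^n$.
\end{proof}

The variety $X$ is not rational, nor even separably unirational. Otherwise the forms $\eta_a$ would pull back to nonzero global sections of $(\Omega^d)^{\otimes3}$ on a projective space. In characteristic $0$, the base of its maximal rationally connected fibration is birational to $Y$.

\section{Torsion in $\K$ and its associated graded ring}\label{torsionsec}
We follow the plan of \cite{BL}. A periodic sequence of varieties with complex multiplication gives an element of finite order, and a Steinitz class bounds that order from below. We use dihedral groups acting on elliptic curves to produce the relation, and Chow motives in place of Hodge structures to detect the element.

Put $\Lambda=\Z$ in characteristic $0$ and $\Lambda=\Z[1/p]$ in characteristic $p$. The following result is obtained from the weight complex of the motive with compact support. See \cite{GS} in characteristic $0$, and \cite{Bon,Kel}, \cite[\S4.1]{BS} and \cite[\S2.2]{Bon2} in general.

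\begin{theorem}\label{motives}
There is a homomorphism from the additive group of $\K$ to the split Grothendieck group of Chow motives with coefficients in $\Lambda$ that sends each smooth projective variety to its motive. It sends $F_d$ into the subgroup generated by the direct summands of motives of smooth projective varieties of dimension at most $d$.
\end{theorem}

Let $E$ be an elliptic curve whose endomorphism ring is the maximal order $\mathcal O$ of an imaginary quadratic field. Put $\mathcal O'=\mathcal O\otimes\Lambda$.

\begin{cor}\label{steinitz}
For each $d\geq0$ there is a homomorphism $s_d:\K\to\operatorname{Cl}(\mathcal O')$ that vanishes on $F_d$ and has the following values for an elliptic curve $E'$. The class $s_d(\LL^j[E'])$ is the Steinitz class of $\Hom(E,E')\otimes\Lambda$ if $j=d$, and is trivial otherwise.
\end{cor}

\begin{proof}
For a motive $M$, the morphisms $h_1(E)(d)\to M$ modulo numerical equivalence form a finitely generated torsion-free $\mathcal O'$-module. Its Steinitz class is additive in $M$. Composing with Theorem \ref{motives} defines $s_d$.

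For the motive of a smooth projective variety $P$, these morphisms come from cycles of dimension $d+1$ on $E\times P$. If $\dim P\leq d$, such a cycle is a combination of components of $E\times P$, and the projector defining $h_1(E)$ kills it. So $s_d$ vanishes on $F_d$.

For $\LL^j[E']$ the cycles have dimension $1+d-j$ on $E\times E'$. Modulo numerical equivalence, the projector kills those of dimension $0$ and $2$. On divisors it cuts out $\Hom(E,E')\otimes\Lambda$.
\end{proof}

Inverting $p$ kills a cyclic subgroup of the class group, so we need class groups of rank two. The following is a version of a construction of Yamamoto \cite{Yam}.

\begin{lemma}\label{fields}
Let $p$ be a prime and $N>1$ a power of a prime $\ell$. There is an imaginary quadratic field $K$ in which $p$ splits and whose class group contains $(\Z/N)^2$.
\end{lemma}

\begin{proof}
For integers $u,v,w$ consider
\[
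Q(X)=w^NX^2-(u^N-v^N+w^N)X+u^N,
\]
so that $Q(0)=u^N$ and $Q(1)=v^N$. Call a prime $q$ \emph{bad} if $Q$ modulo $q$, viewed as a binary form, is zero or has a double root at $0$, $1$ or $\infty$. This means that $q$ divides both $u$ and $v^N-w^N$, or that the same holds after a permutation of $u,v,w$.

Choose two large primes $q_1,q_2\equiv1\pmod{12\ell}$. By the Weil bound there are $g_i\in\mathbb F_{q_i}$ such that $1-g_i^N$ is not an $\ell$-th power. Choose $(u_0,v_0,w_0)$ congruent to
\[
(0,0,1)\bmod6p,\qquad(0,g_1,1)\bmod q_1,\qquad(g_2,0,1)\bmod q_2,
\]
and such that the three differences have distinct absolute values. Put $M=6pq_1q_2$ and $(u,v,w)=(u_0,v_0,w_0)+(Mt,Mt,Mt)$.

The three reductions of $Q$ are $X(X-1)$, $X(X-1+g_1^N)$ and $(X-1)(X-g_2^N)$. So no prime dividing $M$ is bad. Any other bad prime divides $uvw$ and one of three fixed nonzero integers, such as $(v_0-u_0)^N-(w_0-u_0)^N$. For each of these finitely many primes $q\geq5$, choose $t$ modulo $q$ so that $q\nmid uvw$. Then no prime is bad.

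For large $t$ the discriminant of $Q$ is asymptotic to $-3(Mt)^{2N}$. Hence a root $\xi$ of $Q$ generates an imaginary quadratic field $K$, in which $p,q_1,q_2$ split.

At any prime of $K$, write $Q=(\alpha X-\beta)(\alpha'X-\beta')$ with integral factors and $\xi=\beta/\alpha$. Each of $\alpha\alpha'$, $\beta\beta'$ and $(\alpha-\beta)(\alpha'-\beta')$ is an $N$-th power. Since no prime is bad, each of these products has a unit factor. So the valuations of $\alpha$, $\beta$ and $\alpha-\beta$ are multiples of $N$. It follows that $(\xi)=\mathfrak a^N$ and $(1-\xi)=\mathfrak b^N$ for fractional ideals $\mathfrak a,\mathfrak b$.

Suppose that $(\mathfrak a^i\mathfrak b^j)^{N/\ell}$ is principal. Then $\xi^i(1-\xi)^j$ is an $\ell$-th power times a twelfth root of unity. It is therefore an $\ell$-th power modulo the prime over $q_1$ at which $\xi\equiv1-g_1^N$, and this gives $\ell\mid i$. The prime over $q_2$ at which $\xi\equiv g_2^N$ gives $\ell\mid j$. Hence $\mathfrak a$ and $\mathfrak b$ generate a subgroup $(\Z/N)^2$.
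\end{proof}

\begin{theorem}\label{torsion}
Let $k$ be an algebraically closed field. Both $\K$ and $\mathfrak G$ have elements of every finite additive order. In particular, $\K$ is not a free abelian group and $\mathfrak G$ is not a monoid ring over $\Z$.
\end{theorem}

\begin{proof}
It suffices to find, for each prime power $N$, elements of finite order divisible by $N$. Take $K$ from Lemma \ref{fields}, with $p$ the characteristic of $k$, or any prime if the characteristic is $0$. By the theory of complex multiplication and Deuring's reduction theorem, there is an elliptic curve $E$ over $k$ whose endomorphism ring is the maximal order $\mathcal O$ of $K$.

The group $\operatorname{Cl}(\mathcal O')$ is the quotient of $\operatorname{Cl}(\mathcal O)$ by a cyclic subgroup. So some class $\mathfrak a\in\operatorname{Cl}(\mathcal O)$ has image of order $N$. Represent it by prime ideals $\mathfrak l_1,\mathfrak l_2$ whose norms $\ell_1,\ell_2$ are distinct odd primes, invertible in $k$. Put $E_j=E/E[\mathfrak l_1^j]$. This sequence is periodic up to isomorphism, the quotient $E_j/E_j[\mathfrak l_i]$ is isomorphic to $E_{j+1}$, and $\Hom(E,E_j)$ has class $\mathfrak a^{-j}$; see \cite{Wat}.

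Let $G=\Z/\ell_1\ell_2\rtimes\{\pm1\}$. It acts on $\Omega_i=\Z/\ell_i$ by affine maps and on $\Delta=\{\pm1\}$ by multiplication. Over $\Z[1/\ell_i]$, the permutation module of $\Omega_i$ is the sum of the trivial module and $R=\Z[1/\ell_i,\zeta]$. Here $\zeta$ is a root of unity of order $\ell_i$, and $-1$ acts on $R$ by conjugation. The map
\[
R\oplus R\to R\otimes\Z[\Delta],\qquad(x,y)\mapsto(x+\zeta y,\,x+\bar\zeta y),
\]
is equivariant, and its determinant $\bar\zeta-\zeta$ is a unit. So Lemma \ref{product} applies to the two elements $(\Omega_i-1)(\Delta-2)$. As $\Delta^2=2\Delta$, we obtain
\[
\theta=(\Omega_1-1)(\Omega_2-1)(2\Delta-4)\in\mathcal I(G).
\]

Let $G$ act on $E_j$ through $-1$ and the translations by $E_j[\mathfrak l_1\mathfrak l_2]$. The quotient by any subgroup containing a reflection is $\PP^1$. These terms cancel, and so
\[
\rho_{E_j}(\theta)=2\bigl([E_j]-2[E_{j+1}]+[E_{j+2}]\bigr).
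\]
The action is free outside a finite set $Z$. This set contributes nothing, because the number of orbits on $Z\times S$ depends only on the module $\Z[S]$. By Theorem \ref{monic}, the periodic sequence $2f_G(\LL)[E_j]$ is therefore an arithmetic progression. Hence
\[
x=f_G(\LL)\bigl([E_1]-[E_0]\bigr)
\]
has finite order.

Let $d=\deg f_G$. Then $x\in F_{d+1}$, and $s_d(x)=\mathfrak a^{-1}$ has order $N$. Since $s_d$ vanishes on $F_d$, the orders of $x$ and of its image in $F_{d+1}/F_d$ are both divisible by $N$.
\end{proof}

\section{The dimension filtration on $\M_k$}\label{completion}
For the dihedral group of order $12$, tori of dimension four give a relation with a very small polynomial. Write this group as $G=\mathfrak S_3\times\langle z\rangle$, with $z$ of order $2$. Let $C$ be its cyclic subgroup of order $6$, and let $C_2,C_3\subseteq C$ be the subgroups of orders $2$ and $3$.

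Put $\Omega=\{1,2,3\}$, $\Delta=G/C$ and $\Sigma=G/\mathfrak S_3$, and let $\Sigma'$ be the third transitive $G$-set with two elements. Define
\[
\Theta=(\Omega-1)(\Delta\Sigma-\Sigma-\Sigma'-\Delta+2)\in B(G).
\]

\begin{pro}\label{hexagon}
If $G$ acts freely on $Y$, then $\LL(\LL-1)^2\rho_Y(\Theta)=0$.
\end{pro}

\begin{proof}
A relation over the function field of a component of $Y/G$ spreads out to an open subset. By noetherian induction we may therefore enlarge $k$ and assume that $Y$ is a $G$-torsor over $\operatorname{Spec}k$. Then $\rho=\rho_Y$ is a ring homomorphism. For a $G$-variety $V$ write $V_Y=(Y\times V)/G$.

\textbf{Step I: two tori.} Let $T=\Gm^3/\Gm$, where $\mathfrak S_3$ permutes the coordinates and $z$ acts by inversion. Its character lattice is $M=\Z[\omega]$, with $\omega$ a primitive cube root of unity. The group $C$ acts through the units, and a suitable $s\in G\setminus C$ acts by conjugation.

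Let $M'$ be $M$ twisted by the sign character of $G/C$, and let $T'$ be the corresponding torus. It is obtained from $T$ by an automorphism of $G$ that exchanges $\Sigma$ and $\Sigma'$ and preserves $\Omega$ and $\Delta$. On $M\otimes\Z[\Delta]=\Z[\omega]^2$ we have $s(x,y)=(\bar y,\bar x)$. The map
\[
M\oplus M'\to M\otimes\Z[\Delta],\qquad(x,y)\mapsto(x+\omega y,\,x-\bar\omega y),
\]
is equivariant and has determinant $1$. Hence
\begin{equation}\label{weil}
T_Y\times T'_Y\cong R(T_Y),
\end{equation}
where $R$ denotes base change to the quadratic \'etale scheme $\Delta_Y$ followed by Weil restriction to $k$.

\textbf{Step II: their classes.} Let $S\supseteq T$ be the del Pezzo surface of degree $6$, obtained by blowing up the coordinate points of $\PP^2$. Let $\tilde S$ be its blow-up at the identity of $T$. Projection from $(1:1:1)$ gives a morphism $\pi:\tilde S\to\PP(k^3/k)$.

The map $(\pi,\pi\circ z)$ is equivariant, with $z$ exchanging the two factors. It blows down the three curves $x_i=x_j$, which form the $G$-set $\Omega$. By Hilbert's Theorem 90, the twisted target is the Weil restriction of $\PP^1$ along $\Sigma_Y$, whose class is $\rho(t^2+\Sigma t+1)$. Therefore
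\[
[S_Y]=\rho\bigl(t^2+(\Sigma+\Omega-1)t+1\bigr).
\]

The boundary $S\setminus T$ is a hexagon. Its sides form the $G$-set $\Omega\Sigma$, its vertices form $\Omega\Sigma'$, and its twelve flags form $\Omega\Sigma\Delta$. Each side has anticanonical degree $1$, so after twisting it is a projective line over its field of definition. Thus the twisted boundary has class $\rho\bigl(\Omega\Sigma(t+1)-\Omega\Sigma\Delta+\Omega\Sigma'\bigr)$. It follows that $[T_Y]=\rho(P)$ and $[T'_Y]=\rho(P')$, where
\[
P=t^2-(\Omega-1)(\Sigma-1)t+1+\Omega(\Delta\Sigma-\Sigma-\Sigma')
\]
and $P'$ is obtained from $P$ by exchanging $\Sigma$ and $\Sigma'$.

\textbf{Step III: Weil restriction.} If $Z\subseteq V$ is closed with complement $U$, then $R(V)$ decomposes into $R(Z)$, $R(U)$ and $\Delta_Y\times Z\times U$. So $V\mapsto([V],[R(V)])$ is additive for the group law
\[
(x,u)+(y,v)=(x+y,\,u+v+\rho(\Delta)xy)
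\]
on $\K\times\K$. Hence $R$ induces a self-map of $\K$ with $R(x+y)=R(x)+R(y)+\rho(\Delta)xy$.

For $Q\in B(G)[t]$, define $\Nm Q$ by its marks:
\[
\phi_H(\Nm Q)=\begin{cases}\phi_H(Q)^2&\text{if }H\subseteq C,\\ \phi_{H\cap C}(Q)(t^2)&\text{otherwise.}\end{cases}
\]
Then $\Nm(Q_1+Q_2)=\Nm Q_1+\Nm Q_2+\Delta Q_1Q_2$, and $\Nm(Jt^i)=\operatorname{Map}(\Delta,J)\,t^{2i}$ for every $G$-set $J$. These two rules show that $\Nm Q\in B(G)[t]$ and that $R(\rho(Q))=\rho(\Nm Q)$. By \eqref{weil},
\[
\rho(PP'-\Nm P)=0.
\]

\textbf{Step IV: marks.} If $H\subseteq C$, then $\phi_H(P)=\phi_H(P')$ and $\phi_H(\Theta)=0$. For $H\not\subseteq C$ we have $\phi_H(\Delta)=0$, and the other marks are as follows.
\[
\begin{array}{c|c|c|c|c|c}
H\cap C&\phi_H(\Omega)&\phi_H(\Sigma),\ \phi_H(\Sigma')&\phi_H(PP')&\phi_{H\cap C}(P)&\phi_H(\Theta)\\ \hline
1&1&0,2\text{ or }2,0&(t^2-1)^2&(t-1)^2&0\\
C_2&1&0,0&(t^2+1)^2&(t+1)^2&0\\
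C_3&0&0,2\text{ or }2,0&t^4+t^2+1&t^2+t+1&0\\
C&0&0,0&(t^2-t+1)^2&t^2-t+1&-2
\end{array}
\]
So the only nonzero mark of $PP'-\Nm P$ is the one at $G$. It equals
\[
(t^2-t+1)^2-(t^4-t^2+1)=-2t(t-1)^2.
\]
Hence $PP'-\Nm P=t(t-1)^2\Theta$, which proves the proposition.
\end{proof}

\begin{cor}\label{four}
Let $E$ be an elliptic curve over $k$ with a subgroup $C\subseteq E(k)$ of order $6$, and put
\[
x=[E]-[E/C_2]-[E/C_3]+[E/C].
\]
Then $\LL(\LL-1)^2x=0$ in $\K$.
\end{cor}

\begin{proof}
Let $G$ act through $-1$ and the translations by $C$. We have
\[
\Theta=\Delta(\Omega-1)(\Sigma-1)-(\Omega-1)(\Sigma+\Sigma'-2).
\]
The first term has image $x$ under $\rho_E$. In the second, every quotient is $\PP^1$ and the coefficients sum to zero. So $\rho_E(\Theta)=x$.

A point with nontrivial stabilizer is fixed by exactly one reflection, and this reflection fixes exactly one element of $\Omega$. Thus the non-free locus maps equivariantly to $\Omega$, and it is induced from a proper subgroup of $G$. The restriction of $\Theta$ to that subgroup is zero, since all its marks vanish. So we may apply Proposition \ref{hexagon} to the free locus.
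\end{proof}

\begin{example}
Over $\mathbb C$, take $K=\Q(\sqrt{-23})$. A class of order three contains prime ideals of norms $2$ and $3$. In the notation of Theorem \ref{torsion}, Corollary \ref{four} shows that $\LL(\LL-1)^2[E_j]$ is an arithmetic progression of period three. By Corollary \ref{steinitz}, the element $\LL(\LL-1)^2([E_1]-[E_0])\in F_4$ has order exactly three.
\end{example}

To detect $x$ in $\M_k$ we use the cup product. The blow-up computation below is the one that underlies the cobordism invariant of Brasselet, Sch\"urmann and Yokura \cite{BSY}. We apply it to one isotypic part of the cohomology.

We also use Bittner's theorem \cite[Theorem~3.1]{Bit}. It says that in characteristic $0$ the group $\K$ is generated by smooth projective varieties, subject to $[\emptyset]=0$ and the relations $[\tilde P]-[D]=[P]-[Z]$. Here $\tilde P$ is the blow-up of $P$ along a smooth centre $Z$, and $D$ is the exceptional divisor.

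\begin{pro}\label{witt}
Let $E$ be a complex elliptic curve with $\operatorname{End}(E)=\Z$. There is an additive map $w$ from $\M_{\mathbb C}$ to the Witt group $W(\Q)$ such that $w([E'])=\langle d\rangle$ whenever there is an isogeny $E\to E'$ of degree $d$.
\end{pro}

\begin{proof}
Put $V=H^1(E,\Q)$. For a smooth projective variety $P$ let
\[
N(P)=\bigoplus_i\Hom_{\mathrm{HS}}\bigl(V(-i),H^{2i+1}(P,\Q)\bigr).
\]
Every morphism of Hodge structures $V\otimes V\to\Q(-1)$ is a multiple of the cup product. So the equation
\[
\int_P\alpha(u)\cup\beta(v)=b_P(\alpha,\beta)\int_Eu\cup v\qquad(u,v\in V)
\]
defines a bilinear form $b_P$ on $N(P)$. It is symmetric because both cup products are skew. It is nondegenerate by Poincar\'e duality and the semisimplicity of polarizable Hodge structures. Let $w(P)$ be its Witt class.

Let $D\to Z$ be the projectivization of a vector bundle of rank $c$, with hyperplane class $h$. Then $N(D)=\bigoplus_{a=0}^{c-1}h^aN(Z)$. The pairing between the summands $a$ and $a'$ is zero if $a+a'<c-1$, and is $b_Z$ if $a+a'=c-1$. The summands with $2a<c-1$ span a totally isotropic subspace. Hence $w(D)=w(Z)$ for odd $c$, and $w(D)=0$ for even $c$.

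Now suppose that $j:D\to\tilde P$ is the exceptional divisor of a blow-up along $Z$. Then $N(\tilde P)$ is the orthogonal sum of $N(P)$ and $\bigoplus_{a=0}^{c-2}j_*h^aN(Z)$. Since $j^*j_*=-h$, the pairing between the summands $a$ and $a'$ is zero if $a+a'<c-2$, and is $-b_Z$ if $a+a'=c-2$. Hence $w(\tilde P)-w(P)$ is $0$ for odd $c$ and $-w(Z)$ for even $c$.

In both cases $w(\tilde P)-w(D)=w(P)-w(Z)$, so $w$ is defined on the Grothendieck ring. From $w(\PP^1\times P)=0$ we get $w(\LL y)=-w(y)$, so $w$ extends to $\M_{\mathbb C}$.

Finally, let $\pi:E\to E'$ be an isogeny of degree $d$. The space $N(E')$ is spanned by $\alpha=(\pi^*)^{-1}$, and $b_{E'}(\alpha,\alpha)=1/d$.
\end{proof}

\begin{theorem}\label{kernel}
Let $k$ be a field of characteristic $0$. There is a nonzero $x\in\M_k$ with $(\LL-1)^2x=0$. Consequently $\LL-1$ is a zero divisor in $\M_k$, and the map $\M_k\to\widehat\M_k$ is not injective.
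\end{theorem}

\begin{proof}
Let $E$ be the curve $y^2+xy+y=x^3-x$. Its group of rational points has order $6$. Its $j$-invariant $-5^6/28$ is not an integer, so it has no complex multiplication. Let $x$ be the element of Corollary \ref{four}.

If $x$ vanished in $\M_k$, it would vanish over a finitely generated subfield of $k$, and hence over $\mathbb C$. But
\[
w(x)=\langle1,-2,-3,6\rangle.
\]
The form $(a^2-2b^2)-3(c^2-2d^2)$ is anisotropic, because $2$ is not a square modulo $3$. So $w(x)\neq0$, and $x\neq0$ in $\M_k$.

The relation $(\LL-1)^2x=0$ gives $x=(2\LL^{-1}-\LL^{-2})^mx$ for every $m$. Hence $x$ lies in every step of the filtration and maps to zero in $\widehat\M_k$.
\end{proof}

The Grothendieck ring of stacks with affine stabilizers is obtained from $\M_k$ by inverting all $\LL^n-1$ \cite{Ek}. So $\M_k$ does not inject into that ring either.

We finish by showing that the polynomial in Proposition \ref{hexagon} is optimal. This is the only place where we use the Hodge atoms of the preprint \cite{KKPY}, which rest on \cite{Iri}. To each smooth projective complex variety $P$, that theory attaches a finite multiset $\mathsf{CF}(P)$ of atoms, and each atom has a well-defined dimension. We need the following properties:
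\begin{itemize}
\item $\mathsf{CF}$ is additive on disjoint unions;
\item $\mathsf{CF}(\tilde P)=\mathsf{CF}(P)+(c-1)\mathsf{CF}(Z)$ and $\mathsf{CF}(D)=c\,\mathsf{CF}(Z)$, in the notation above;
\item if $P$ is connected and $K_P$ is nef, then $\mathsf{CF}(P)$ is a single atom, of dimension $\dim H^*(P,\Q)$.
\end{itemize}

\begin{pro}
Let $Y$ be a connected \'etale $G$-cover of a complex curve of genus $2$, and put $y=\rho_Y(\Theta)$. For $g\in\Z[t]$ we have $g(\LL)y=0$ if and only if $t(t-1)^2$ divides $g$. The image of $y$ in $\M_{\mathbb C}$ has infinite order and maps to zero in $\widehat\M_{\mathbb C}$.
\end{pro}

\begin{proof}
The element $y$ is $[Y]$ plus a combination of curves whose genus is at least $2$ and smaller than that of $Y$. Let $a(P)$ be the multiplicity in $\mathsf{CF}(P)$ of the atom of $Y$. For connected $P$ put
\[
\mu(P)=a(P)\bigl(1+\tfrac12\varepsilon\dim P\bigr)\in\Q[\varepsilon]/(\varepsilon^2).
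\]
The properties above give Bittner's relations for $\mu$, as well as $\mu(\LL v)=(1+\varepsilon)\mu(v)$. So $\mu$ extends to $\M_{\mathbb C}$. Since $\mu(y)=1+\varepsilon/2$, the element $y$ has infinite order there, and $g(\LL)y=0$ forces $(t-1)^2\mid g$.

The quotient of the Grothendieck ring by $\LL$ is free abelian on the stable birational classes \cite{LL}, and $y$ is nonzero in it. So $g(\LL)y=0$ also forces $g(0)=0$. The remaining assertions follow from Proposition \ref{hexagon}.
\end{proof}

\section{Further Remarks}
The dimension $n$ in Theorem \ref{main} is very large, and we have not tried to reduce it.

\begin{que}
What is the least $n$ for which an irrational irreducible complex variety has class $\LL^n$?
\end{que}

Over $\mathbb C$, Question \ref{LLQ} has a positive answer in dimension one \cite{LS} and a negative answer in dimension three \cite{HL}. We do not settle dimension two.

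Our proof of Theorem \ref{kernel} uses Bittner's presentation, so it does not apply in positive characteristic. Theorem \ref{monic} still produces elements that vanish in $\widehat\M_k$, but we have no invariant to show that they are nonzero in $\M_k$.

\begin{que}
Is $\M_k\to\widehat\M_k$ injective for any field $k$ of positive characteristic?
\end{que}

\end{document}
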